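\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\lc}{lc}
\newcommand{\id}{\mathrm{id}}
\newcommand{\XX}{\mathbf X}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
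\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem*{Question}{Question}

\title[Relations in tame automorphism groups]{Relations in tame automorphism groups of higher rank, and spheres of monomial valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lamy and Przytycki attached to the tame automorphism group of the affine $n$-space a metric space of monomial valuations. They proved that it is CAT(0) for $n=3$ in characteristic zero, and asked whether simple connectedness or non-positive curvature persists in higher dimension. We prove that, over any field, this space is not simply connected for $n\ge 4$ and is not non-positively curved for $n\ge 5$. We also show that Umirbaev's presentation of the tame group in three variables extends to no dimension $n\ge 4$, even after adding all relations up to a given degree. Moreover, for $n\ge 4$ the tame group is not finitely presented over the affine group, and a family of Kazhdan groups of Caprace and Kassabov consists of groups that are not finitely presented.

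All these results come from one restriction on the coordinates of a polynomial automorphism, which we prove with the trace of Frobenius: on the generic fibre of a sufficiently degenerate fibration, their leading exponents generate a cone that avoids the diagonal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Higher tame groups}
Let $k$ be a field. The \emph{tame group} $\Tame_n(k)$ is the group of automorphisms of $A=k[x_1,\ldots,x_n]$ generated by the \emph{elementary} automorphisms. These replace one variable $x_i$ with $\lambda x_i+P$, where $\lambda\in k^*$ and $P$ does not involve $x_i$. For $n=2$, the group is an amalgamated product by the work of H.~Jung and W.~van der Kulk \cite{Jung,Kulk}, and thus acts on a tree. For $n=3$ and $k$ of characteristic zero, U.~Umirbaev \cite{Umirbaev} obtained a presentation from the reduction theory of \cite{SU}; see also \cite{Wright,Lamy}. S.~Lamy and P.~Przytycki \cite{LP} then gave a geometric form to this structure. For every $n$ and every $k$, they constructed a complete length space $\XX_n$ of dimension $n-1$ on which $\Tame_n(k)$ acts, whose points are monomial valuations and which plays the role of a Bruhat--Tits building. They proved that $\XX_3$ is CAT(0) in characteristic zero. \emph{How much of this picture survives in higher dimension?} Our first result is the following.

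\begin{maintheorem}\label{thm:spheres}
Let $k$ be a field and let $n\ge 4$. For each $i\in\{1,\ldots,n-3\}$, the image of the Hurewicz map
\[
\pi_i(\XX_n)\longrightarrow H_i(\XX_n,\ZZ)
\]
has infinite rank. In particular, $\XX_n$ is not simply connected, and for $n\ge 5$ it is not locally $\mathrm{CAT}(0)$.
\end{maintheorem}

It was observed in \cite{LP} that, over $\CC$, the non-linearisable finite group action of \cite{FMJ} prevents $\XX_n$ from being CAT(0) when $n\ge 5$. This argument does not tell which of the two ingredients of the CAT(0) property fails, and says nothing about $n=4$. The following was left open in \cite[\S1]{LP}:

\begin{Question}[S.~Lamy and P.~Przytycki]
For $n\ge 5$, is $\XX_n$ simply connected, or is it non-positively curved? Is $\XX_4$ a CAT(0) space?
\end{Question}

By Theorem~\ref{thm:spheres}, all three answers are negative.

\medskip

We next turn to presentations. Say that a relation between elementary automorphisms \emph{has two indices} if its letters modify at most two of the variables, and that it has \emph{degree at most $D$} if all its initial segments are automorphisms of degree at most $D$. Umirbaev's relations make sense for every $n$, and follow from the relations with two indices (Remark~\ref{rem:Umirbaev}).

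\begin{maintheorem}\label{thm:Umirbaev}
Let $k$ be a field, let $n\ge 4$ and let $D\ge 1$. Let $G_D$ be the group generated by the elementary automorphisms, subject to all relations with two indices and all relations of degree at most $D$. Then the abelianisation of the kernel of
\[
G_D\longrightarrow \Tame_n(k)
\]
has infinite rank. In particular, Umirbaev's relations do not define $\Tame_n(k)$.
\end{maintheorem}

The missing relations that we find are explicit. For instance, the automorphisms
\[
\alpha=(t,\;x-2yu-t^4u^2,\;y+t^4u,\;u),\qquad \beta=(t,\;x,\;y,\;u+t^4x+y^2)
\]
of $k[t,x,y,u]$ are such that $\alpha$ commutes with $\beta\alpha\beta^{-1}$, and this does not follow from Umirbaev's relations.

Changing the generators does not help. Call a set of automorphisms \emph{bounded} if the degrees of its elements and of their inverses are bounded. Let $\Gamma_n\subseteq\Tame_n(k)$ be the group generated by the finitely many elementary automorphisms $x_i\mapsto x_i+M$, where $M$ is a monomial of degree $1$ or $2$, with coefficient $1$, in the other variables.

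\begin{maintheorem}\label{thm:bounded}
Let $k$ be a field, let $n\ge 4$ and let $\Gamma_n\subseteq G\subseteq\Aut_k(A)$ be a group. Then $G$ has no presentation with a bounded set of generators and relations of bounded length. In particular, $G$ is not finitely presented.
\end{maintheorem}

We give two applications. In characteristic zero and for $n\ge 3$, a theorem of H.~Derksen \cite[Theorem~5.2.1]{Essen} says that $\Tame_n(k)$ is generated by the affine group $\Aff_n(k)$ and the single automorphism $x_1\mapsto x_1+x_2^2$. Over $\FF_p$, P.-E.~Caprace and M.~Kassabov studied the group $G_{\FF_p,(1,\ldots,1,2)}$ generated by the $n$ elementary automorphisms
\[
x_1\mapsto x_1+x_2,\quad\ldots,\quad x_{n-1}\mapsto x_{n-1}+x_n,\quad x_n\mapsto x_n+x_1^2,
\]
and proved that it has Kazhdan's property (T) for $n\ge 3$ and $p\ge 11$ \cite[Theorem~1.1]{CK}.

\begin{maincorollary}\label{cor:fp}
Let $n\ge 4$.
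\begin{enumerate}
\item In characteristic zero, the kernel of Derksen's surjection $\Aff_n(k)\ast\ZZ\to\Tame_n(k)$ is not the normal closure of a finite set.
\item For each odd prime $p$, the group $G_{\FF_p,(1,\ldots,1,2)}$ is not finitely presented.
\end{enumerate}
\end{maincorollary}

Two natural questions are not decided by our results:

\begin{Question}
Is $\XX_4$ locally CAT(0)? For $n\ge 4$, is $\Tame_n(k)$ defined by relations of bounded length in the (unbounded) set of all elementary automorphisms?
\end{Question}

\subsection{Leading exponents of coordinates}\label{sec:introexp}

The proofs use no reduction theory. We fix instead one fibration of the affine space, and look at all coordinate systems, compatible with it or not, from its generic fibre.

Choose integers $2\le s\le n-2$ and $N\ge 2$, put $m=n-s-1\ge 1$, and rename the variables of $A$ as $t_1,\ldots,t_m,x,y,u_1,\ldots,u_{s-1}$. Set
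\begin{equation}\label{eq:setup}
\tau=t_1\cdots t_m,\qquad f=\tau^{2N},\qquad \Delta=fx+y^2,\qquad u_s=\Delta+u_1+\cdots+u_{s-1}.
\end{equation}
Every element of $A$ is a polynomial in $y,u_1,\ldots,u_s$ with coefficients in $k(t_1,\ldots,t_m)$. We order the monomials in these $s+1$ variables by total degree, and then lexicographically with $u_s>\cdots>u_1>y$.

\begin{maintheorem}\label{thm:estimate}
Let $P\in A$ have leading monomial $(yu_1\cdots u_s)^e$, with $e\ge 1$. Then the degree of $P$ with respect to any coordinate system of $A$ is at least $e(n+N-2)$.
\end{maintheorem}

It follows that the leading exponents of the members of a coordinate system generate a cone that does not contain $\one=(1,\ldots,1)$. Each coordinate system thus gives a convex subset of $\RR^{s+1}/\RR\one$ that avoids the origin. We use these sets to map $\XX_n$ to a sphere of dimension $s-1$ and, for $s=2$, to attach a winding number to each relation.

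\subsection{Relation to other work}

\subsubsection{Stable tameness}
The commutator of the above maps $\alpha$ and $\beta$ is an automorphism of Nagata type, extended to a fourth variable. This formula is due to M.~Smith \cite{Smith}, who used it to prove that Nagata's automorphism is stably tame. Our spheres and relations are built from her construction. What is new is an invariant that detects them.

\subsubsection{The trace of Frobenius}
Three known ideas enter the proof of Theorem~\ref{thm:estimate}. A polynomial whose leading monomial is the product of the variables yields a Frobenius splitting \cite{Knutson}. The trace of Frobenius contracts degrees \cite{Anderson}. Finally, traces that do not vanish on the fibres of a fibration force positivity on its base \cite{Patakfalvi}. We prove the elementary forms that we need. The Cartier operator was recently used by S.~Bara\'nczuk and T.~\'Slusarski \cite{BS} to show that tame groups over finite fields are not finitely generated. Their result concerns generators, whereas Theorem~\ref{thm:bounded} concerns relations and applies to finitely generated groups.

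\subsubsection{Cremona groups}
The technique of defining an invariant on the generic fibre of one fibration, with data so complicated that relations of bounded type cannot affect it, is used for Cremona groups in \cite{BLZ} and \cite{BSY}. There, the bound comes from the boundedness of Fano varieties and produces quotients. Here it comes from Theorem~\ref{thm:estimate}, holds in every characteristic, and produces invariants of relations.

\section{Preliminaries on tame automorphisms}

\subsection{Elementary automorphisms and relations}

We identify $\varphi\in\Aut_k(A)$ with the \emph{coordinate system} $(\varphi_1,\ldots,\varphi_n)$, where $\varphi_i=\varphi(x_i)$. The \emph{degree} of $\varphi$ is the largest degree of its components. For $P\in A$, we write $\deg_\varphi P$ for the degree of $P$ as a polynomial in $\varphi_1,\ldots,\varphi_n$. Products are compositions of algebra homomorphisms, so $(\varphi\psi)_i=\psi_i(\varphi_1,\ldots,\varphi_n)$ and
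\begin{equation}\label{eq:deg}
\deg_\varphi(\varphi\psi)_i=\deg\psi_i .
\end{equation}

We denote by $\sigma(i,\lambda,P)$ the elementary automorphism $x_i\mapsto\lambda x_i+P$, call $i$ its \emph{index}, and write $\sigma_i(P)=\sigma(i,1,P)$. The systems $\varphi$ and $\varphi\,\sigma(i,\lambda,P)$ differ at most in their $i$-th components. If $i\ne j$, if $Q$ does not involve $x_i$ and if $P$ involves neither $x_i$ nor $x_j$, then
\begin{equation}\label{eq:conj}
\sigma_j(P)\,\sigma_i(Q)\,\sigma_j(P)^{-1}=\sigma_i\big(Q|_{x_j\mapsto x_j+P}\big).
\end{equation}

Let $\mathcal F$ be the free group on the symbols $\sigma(i,\lambda,P)$. A \emph{relation} is an element of the kernel of $\mathcal F\to\Tame_n(k)$. For $W\in\mathcal F$, we write $\varphi W$ for the product of $\varphi$ with the image of $W$.

\begin{rem}\label{rem:Umirbaev}
The relations of \cite{Umirbaev} form three families:
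\begin{enumerate}
\item $\sigma(i,\lambda,P)\,\sigma(i,\lambda',Q)=\sigma(i,\lambda\lambda',\lambda'P+Q)$;
\item $\gamma^{-1}\sigma(i,\lambda,Q)\,\gamma=\sigma(i,\lambda,\gamma^{-1}(Q))$, where $\gamma=\sigma(j,\lambda',P)$, $j\ne i$, and $P$ involves neither $x_i$ nor $x_j$;
\item $\gamma^{-1}\sigma(i,\lambda,Q)\,\gamma=\sigma(i',\lambda,\gamma(Q))$, where $\gamma=\sigma(l,-1,x_j)\sigma(j,1,-x_l)\sigma(l,1,x_j)$ is the transposition of $x_j$ and $x_l$, and $x_{i'}=\gamma(x_i)$.
\end{enumerate}
The first two have two indices, and so does the third if $i\in\{j,l\}$. If $i\notin\{j,l\}$, the third is obtained by applying the second three times.
\end{rem}

\subsection{The space of monomial valuations}

For $\varphi\in\Aut_k(A)$ and $a\in\RR_{>0}^n$, let $\deg_{\varphi,a}$ be the weighted degree on $A=k[\varphi_1,\ldots,\varphi_n]$ that gives the weight $a_i$ to $\varphi_i$. Its opposite is a monomial valuation.

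\begin{mydef}[\cite{LP}]
The space $\XX_n$ is the set of all $\deg_{\varphi,a}$ with $\varphi\in\Tame_n(k)$, up to multiplication by a positive constant. For $\varphi$ fixed, these classes form the \emph{apartment} of~$\varphi$. It is identified with a Euclidean hyperplane of $\RR^n$ by scaling $a$ so that $\prod a_i=1$ and taking $(\log a_1,\ldots,\log a_n)$. The distance between two points of $\XX_n$ is the infimum of the lengths of the chains of segments joining them, each segment lying in an apartment.
\end{mydef}

It is proven in \cite{LP} that this makes $\XX_n$ a complete length space, for every $n$ and every field. The largest weight $\max a_i$ only depends on the function $\nu=\deg_{\varphi,a}$, since it is the least $r$ such that the elements $P$ with $\nu(P)\le r$ generate $A$. From now on, we represent each point of $\XX_n$ by the unique function $\nu$ in its class whose largest weight is $1$.

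\begin{lem}\label{lem:weights}
The following hold:
\begin{enumerate}
\item If $\deg_{\varphi,a}\psi_i\le b_i$ and $\deg_{\psi,b}\varphi_i\le a_i$ for each $i$, then $\deg_{\varphi,a}=\deg_{\psi,b}$.
\item If $\nu,\nu'\in\XX_n$ are at distance $\delta$, then $\nu'(P)\le \exp(2\delta)\,\nu(P)$ for each $P\in A\setminus\{0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1): Expanding a polynomial into monomials in the $\psi_i$, the first condition gives $\deg_{\varphi,a}\le\deg_{\psi,b}$. The second one gives the opposite inequality.

(2): Along a segment of length $\ell$ in an apartment, each $\log a_i$ varies by at most $\ell$, and so does their maximum. Hence each ratio $a_i/\max_j a_j$ is multiplied by at most $\exp(2\ell)$. We multiply these bounds along a chain and take the infimum.
\end{proof}

\subsection{The trace of Frobenius}\label{sec:trace}

In this paragraph $k$ is finite, $q>1$ is a power of $|k|$, and $S$ is a polynomial ring in $n$ variables over $k$. If $\varphi$ is a coordinate system of $S$, each $P\in S$ is uniquely written as
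\begin{equation}\label{eq:expansion}
P=\sum_{b\in\{0,\ldots,q-1\}^n}P_b^{\,q}\,\varphi^b,\qquad P_b\in S.
\end{equation}
Put $b_0=(q-1,\ldots,q-1)$ and $T_\varphi(P)=P_{b_0}$. The map $T_\varphi$ is $k$-linear and satisfies $T_\varphi(Q^qP)=Q\,T_\varphi(P)$. This rule extends it uniquely to the field of fractions. It sends a Laurent monomial $\varphi^b$ onto $\varphi^{(b-b_0)/q}$ if every $b_i$ is congruent to $-1$ modulo $q$, and onto $0$ otherwise. The next lemma is classical, see \cite[\S1.3]{BK}.

\begin{lem}\label{lem:trace}
Let $\varphi,\psi$ be two coordinate systems of $S$.
\begin{enumerate}
\item There is $\lambda\in k^*$ such that $T_\psi=\lambda T_\varphi$.
\item If $P\in S$ and $T_\varphi(P)\ne0$, then $\deg_\varphi P\ge q\deg_\varphi T_\varphi(P)+(q-1)n$.
\end{enumerate}
\end{lem}
\begin{proof}
(1): For $b,b'\in\{0,\ldots,q-1\}^n$, the element $T_\varphi(\varphi^{b_0-b}\varphi^{b'})$ is $1$ if $b=b'$ and $0$ otherwise. Therefore $Q=\sum_bT_\psi(\varphi^b)^q\varphi^{b_0-b}$ satisfies $T_\psi(P)=T_\varphi(QP)$ for all $P$. By symmetry, there is $Q'\in S$ with $T_\varphi(P)=T_\psi(Q'P)$ for all $P$. Then $T_\varphi$ vanishes on all multiples of $QQ'-1$. Multiplying by the $\varphi^{b_0-b}$, we see that all terms of the expansion \eqref{eq:expansion} of $QQ'-1$ are zero. So $QQ'=1$ and $Q\in k^*$.

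(2): No monomial in the $\varphi_i$ occurs in two different terms of \eqref{eq:expansion}.
\end{proof}

\section{Leading exponents on a generic fibre}\label{sec:exponents}

We fix $s$ and $N$ as in Section~\ref{sec:introexp}, keep the notation \eqref{eq:setup}, and write $R=k[t_1,\ldots,t_m]$. This section contains the proof of Theorem~\ref{thm:estimate} and its translation into convex geometry.

\subsection{Poles of leading coefficients}

As $x=(\Delta-y^2)/f$ and $\Delta=u_s-u_1-\cdots-u_{s-1}$, we have
\[
A\subseteq A[1/\tau]=R[1/\tau][y,u_1,\ldots,u_s].
\]
A non-zero $P\in A$ thus has a \emph{leading exponent} $\mu(P)\in\NN^{s+1}$ and a \emph{leading coefficient} $\lc(P)\in R[1/\tau]$, for the order of Section~\ref{sec:introexp}. The first is additive on products, and the second is multiplicative. If $e_0,\ldots,e_s$ is the standard basis of $\RR^{s+1}$, then
\[
\mu(y)=e_0,\qquad \mu(u_j)=e_j,\qquad \mu(x)=2e_0,\qquad \lc(x)=-1/f.
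\]

\begin{lem}\label{lem:poles}
Let $P\in A\setminus\{0\}$ and write $\mu(P)=(a_0,\ldots,a_s)$. Then $f^{\lfloor a_0/2\rfloor}\lc(P)\in R$. In particular, $\mu(P)=0$ if and only if $P\in R$.
\end{lem}
\begin{proof}
The equality $y^2=u_s-u_1-\cdots-u_{s-1}-fx$ shows that $A$ is spanned over $R$ by the products $x^iy^ju_1^{b_1}\cdots u_s^{b_s}$ with $j\in\{0,1\}$. Such a product has leading exponent $(2i+j,b_1,\ldots,b_s)$ and leading coefficient $(-f)^{-i}$. These exponents being pairwise distinct, the leading term of an $R$-linear combination is the leading term of one of its summands.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:estimate}}

We first compare the trace of $A$ with that of the polynomial subring $A'=R[y,u_1,\ldots,u_s]$, which has the same field of fractions.

\begin{lem}\label{lem:jacobian}
Suppose that $k$ and $q$ are as in Section~$\ref{sec:trace}$. Let $\psi$ be the coordinate system $(t_1,\ldots,t_m,y,u_1,\ldots,u_s)$ of $A'$. For each $\varphi\in\Aut_k(A)$, there is $\lambda\in k^*$ such that
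\[
T_\varphi(P)=\lambda\, T_\psi(f^{q-1}P)\qquad\text{for all }P\in A.
\]
\end{lem}
\begin{proof}
The tuple $\psi'=(t_1,\ldots,t_m,fx,y,u_1,\ldots,u_{s-1})$ is another coordinate system of $A'$. By Lemma~\ref{lem:trace}(1), applied to $A$ and to $A'$, it suffices to prove that $T_{\id}(P)=T_{\psi'}(f^{q-1}P)$. We may assume that $P=x^iM$, where $M$ is a monomial in the other variables of $A$. Then $f^{q-1}P=f^{q-1-i}(fx)^iM$ is a Laurent monomial in $\psi'$. If $i\not\equiv-1\pmod q$, both sides are zero. If $i=qi'+q-1$, then $f^{q-1-i}=(f^{-i'})^q$, and
\[
T_{\psi'}(f^{q-1}P)=f^{-i'}\,T_{\psi'}\big((fx)^iM\big)=T_{\id}(x^iM).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Let $\varphi\in\Aut_k(A)$ and let $P\in A$ be such that $\mu(P)=e\one$.

We first reduce to a finite field. Let $\Lambda\subseteq k$ be a finitely generated subring that contains the coefficients of $P$, $\varphi$ and $\varphi^{-1}$, and the inverse of one non-zero coefficient of the Laurent polynomial $\lc(P)$. The expansion of $P$ in $t_1^{\pm1},\ldots,t_m^{\pm1},y,u_1,\ldots,u_s$ has coefficients in $\Lambda$. We reduce modulo a maximal ideal of $\Lambda$, whose residue field is finite. Then $\varphi$ remains an automorphism, $\mu(P)$ is unchanged, and $\deg_\varphi P=\deg\varphi^{-1}(P)$ does not increase. So we may assume that $k$ is finite.

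Let $q\ge N$ be a power of $|k|$. Write $q-1=je+\rho$ with $0\le\rho<e$, and put
\[
Q=P^j\,(yu_1\cdots u_s)^{\rho}\in A,\qquad h=f^{q-1}\lc(Q).
\]
We have $\mu(Q)=(q-1)\one$. By Lemma~\ref{lem:poles}, $h$ is a non-zero element of $R$, divisible by $f^{\lceil(q-1)/2\rceil}$ and thus by $\tau^{N(q-1)}$. Choose a monomial $t^a$ that occurs in $h$, and choose $c\in\{0,\ldots,q-1\}^m$ such that $a_i+c_i\equiv-1\pmod q$ for each $i$.

We now compute $g=T_\varphi(t^cQ)$ with Lemma~\ref{lem:jacobian}. As our order refines the total degree, all monomials in $y,u_1,\ldots,u_s$ that occur in $Q$ have degree at most $(s+1)(q-1)$. The leading one is therefore the only one whose exponents are all congruent to $-1$ modulo $q$. Hence
\[
g=\lambda\,T_\psi\big(t^ch\,(yu_1\cdots u_s)^{q-1}\big)\in R.
\]
This element is non-zero by the choice of $c$, since distinct monomials that are not killed by $T_\psi$ have distinct images. In each monomial of $g$, the exponent of $t_i$ is an integer which is at least
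\[
\frac{N(q-1)-(q-1)}{q}=N-1-\frac{N-1}{q}>N-2 .
\]
So $\tau^{N-1}$ divides $g$. Writing $d=\deg_\varphi\tau\ge1$, we get $\deg_\varphi g\ge(N-1)d$. Moreover $t^c$ divides $\tau^{q-1}$, so Lemma~\ref{lem:trace}(2) yields
\[
(q-1)d+j\deg_\varphi P+\rho\deg_\varphi(yu_1\cdots u_s)\;\ge\;\deg_\varphi(t^cQ)\;\ge\; q(N-1)d+(q-1)n .
\]
We divide by $q$ and let $q$ tend to infinity. As $j/q$ tends to $1/e$ and $\rho<e$, we find
\[
\frac{\deg_\varphi P}{e}\ge n+(N-2)d\ge n+N-2.\qedhere
\]
\end{proof}

\subsection{The convex set of a coordinate system}

Let $V=\RR^{s+1}/\RR\one$ and let $\pr\colon\RR^{s+1}\to V$ be the projection.

\begin{mydef}
Let $\varphi\in\Aut_k(A)$ and $D\ge1$. We denote by $K(\varphi)$ the convex cone generated by $\mu(\varphi_1),\ldots,\mu(\varphi_n)$, and by $K_D(\varphi)$ the convex cone generated by all $\mu(P)$ with $P\ne0$ and $\deg_\varphi P\le D$. We put
\[
C(\varphi)=\pr\big(K(\varphi)\setminus\{0\}\big),\qquad C_D(\varphi)=\pr\big(K_D(\varphi)\setminus\{0\}\big).
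\]
\end{mydef}

Both sets are convex, because the cones lie in $\RR_{\ge0}^{s+1}$. They are non-empty by Lemma~\ref{lem:poles}, because some component of $\varphi$ is not in $R$.

\begin{cor}\label{cor:convex}
For each $\varphi\in\Aut_k(A)$, the following hold:
\begin{enumerate}
\item If $\psi\in\Aut_k(A)$ has degree at most $D$, then $C(\varphi\psi)\subseteq C_D(\varphi)$.
\item If $(s+1)D<n+N-2$, then $0\notin C_D(\varphi)$.
\item We always have $0\notin C(\varphi)$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) follows from \eqref{eq:deg}.

(2): If $0\in C_D(\varphi)$, then $\one$ is a non-negative combination of finitely many generators of $K_D(\varphi)$. These being integral vectors, the coefficients can be chosen rational. Clearing denominators, we find $e\ge 1$ and a product $P=P_1\cdots P_l$ such that $\mu(P)=e\one$, with $\deg_\varphi P_i\le D$ and $\mu(P_i)\ne0$ for each $i$. Summing the entries of $\mu(P)$ gives $l\le(s+1)e$. So $\deg_\varphi P\le(s+1)eD<e(n+N-2)$, which contradicts Theorem~\ref{thm:estimate}.

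(3) follows from (2) with $D=1$, as $s+1<n$ and $N\ge2$.
\end{proof}

\section{Spheres in the space of monomial valuations}

We keep the notation of Section~\ref{sec:exponents}. We construct a map from $\XX_n$ to $V\setminus\{0\}$, then a map from a sphere of dimension $s-1$ to $\XX_n$, and we compute the degree of their composition.

\subsection{A map to a punctured vector space}

\begin{prop}\label{prop:theta}
There is a continuous map $\theta_N\colon\XX_n\to V\setminus\{0\}$ that sends the apartment of $\varphi$ into $C(\varphi)$, for each $\varphi\in\Tame_n(k)$.
\end{prop}
\begin{proof}
For $\nu\in\XX_n$ and $r>0$, put
\[
M_\nu(r)=\max\{\mu(P)\mid P\in A\setminus\{0\},\ \nu(P)\le r\}\in\NN^{s+1},
\]
where the maximum is taken for our monomial order. Suppose that $\nu$ lies in the apartment of $\varphi$. The vector space $\{P\mid\nu(P)\le r\}$ is spanned by finitely many monomials in the $\varphi_i$. So the maximum exists and is attained at one of them, and $M_\nu(r)\in K(\varphi)$. For $r\ge1$ this space contains every $\varphi_i$, so $M_\nu(r)\ne0$. The function $M_\nu$ is a step function, with finitely many jumps in each bounded interval. We define
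\[
\theta_N(\nu)=\pr\int_1^2M_\nu(r)\,dr .
\]
This only depends on $\nu$, belongs to $C(\varphi)$, and is non-zero by Corollary~\ref{cor:convex}(3).

It remains to prove continuity at $\nu$. Let $\nu'$ be at distance $\delta$ from $\nu$, with $\kappa=\exp(2\delta)\le2$. By Lemma~\ref{lem:weights}(2), we have
\[
M_\nu(r/\kappa)\le M_{\nu'}(r)\le M_\nu(\kappa r)
\]
for the monomial order. For $r\in[1,2]$, the sum of the entries of $M_{\nu'}(r)$ is then at most that of $M_\nu(4)$. Moreover, $M_{\nu'}(r)=M_\nu(r)$ unless $M_\nu$ has a jump in $[r/\kappa,\kappa r]$. The measure of the set of such $r\in[1,2]$ tends to $0$ with $\delta$, so $\theta_N(\nu')$ tends to $\theta_N(\nu)$.
\end{proof}

\subsection{Construction of the spheres}

For each subset $I\subseteq\{1,\ldots,s\}$, we write $u_I=\sum_{i\in I}u_i$ and
\[
x_I=x-2yu_I-fu_I^2,\qquad y_I=y+fu_I,
\]
so that $fx_I+y_I^2=\Delta$. For $j\in\{1,\ldots,s\}$, we consider the $n$-tuple
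\[
\varphi_{I,j}=\big(t_1,\ldots,t_m,\;x_I,\;y_I,\;(u_i)_{i\ne j}\big).
\]
These tuples are related by the equalities
\begin{gather}
u_s-u_1-\cdots-u_{s-1}=fx_I+y_I^2,\label{eq:move1}\\
x_{I\cup\{i\}}=x_I-2y_Iu_i-fu_i^2,\qquad y_{I\cup\{i\}}=y_I+fu_i\qquad(i\notin I).\label{eq:move2}
\end{gather}
The substitution \eqref{eq:move2} is inverted by replacing $u_i$ with $-u_i$. We use the convention $\max\varnothing=0$.

\begin{lem}\label{lem:systems}
Each $\varphi_{I,j}$ is a tame automorphism. The cone $K(\varphi_{I,j})$ is generated by $e_{\max I}$ and by the $e_i$ with $i\in\{1,\ldots,s\}\setminus\{j\}$.
\end{lem}
\begin{proof}
By \eqref{eq:move1}, one passes from $\varphi_{I,j}$ to $\varphi_{I,l}$ by one elementary automorphism and a permutation of the components. If $i\notin I$ and $i\ne j$, then \eqref{eq:move2} shows that one passes from $\varphi_{I,j}$ to $\varphi_{I\cup\{i\},j}$ by two elementary automorphisms. As $s\ge2$, each tuple is reached in this way from $\varphi_{\varnothing,s}=\id$.

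We have $\mu(y_I)=e_{\max I}$. As $\Delta$ is linear in the $u_i$ and $fx_I=\Delta-y_I^2$, we also have $\mu(x_I)=2e_{\max I}$. This gives the second assertion.
\end{proof}

Let $\Sph$ be the boundary of the cube $[-1,1]^s$. It is a sphere of dimension $s-1$, covered by the closed cells
\[
\Sph_{I,j}=\{z\in\Sph\mid |z_j|=1,\ \ z_i\le0\text{ for }i\in I,\ \ z_i\ge0\text{ for }i\notin I\}.
\]

\begin{prop}\label{prop:iota}
There is a continuous map $\iota_N\colon\Sph\to\XX_n$ that sends each cell $\Sph_{I,j}$ into the apartment of $\varphi_{I,j}$.
\end{prop}
\begin{proof}
Let $d=2Nm$ be the degree of $f$. We send $z\in\Sph_{I,j}$ onto the class of the weighted degree that gives the following weights to the components of $\varphi_{I,j}$:
\[
\begin{array}{|c|c|c|c|}
\hline
t_1,\ldots,t_m & x_I & y_I & u_i\\ \hline
1 & d+2 & d+1 & 1+(2d+1)|z_i|\\ \hline
\end{array}
\]
This is continuous on each cell, so we only need to check that the result does not depend on the cell containing $z$. Two such cells are connected by a sequence of changes of the following two kinds, and we apply Lemma~\ref{lem:weights}(1) to each of them.

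Suppose that $j$ is replaced with $l$, where $|z_j|=|z_l|=1$. Then $u_j$, $u_l$, $fx_I$ and $y_I^2$ all have weight $2d+2$, and the other $u_i$ have weight at most $2d+2$. So \eqref{eq:move1} expresses each of $u_j,u_l$ in the other system by a polynomial of weighted degree at most $2d+2$.

Suppose that $I$ and $I\cup\{i\}$ are exchanged, where $z_i=0$. Then $i\ne j$ and $u_i$ has weight $1$. In \eqref{eq:move2} and in its inverse, all terms of the first formula have weight $d+2$, and all terms of the second have weight $d+1$.
\end{proof}

\subsection{The degree of the spheres and the proof of Theorem~\ref{thm:spheres}}

The rays of $V$ form a sphere of dimension $s-1$. A continuous map $\Sph\to V\setminus\{0\}$ thus has a degree, well defined up to sign.

\begin{prop}\label{prop:degree}
The map $\theta_N\circ\iota_N$ has degree $\pm1$.
\end{prop}
\begin{proof}
For $z\in\Sph_{I,j}$, put
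\[
g(z)=\sum_{i=1}^s(1-|z_i|)\,e_i+\Big(\min_i|z_i|\Big)\,e_{\max I}\in\RR^{s+1}.
\]
The last term vanishes wherever $I$ is not determined by $z$, so $g$ is well defined and continuous on $\Sph$. It never vanishes, and $g(\Sph_{I,j})\subseteq K(\varphi_{I,j})$ by Lemma~\ref{lem:systems}. Hence both $\pr\circ g$ and $\theta_N\circ\iota_N$ send $\Sph_{I,j}$ into the convex set $C(\varphi_{I,j})$, which avoids the origin. The straight-line homotopy shows that they have the same degree.

Each element of $V$ has a unique representative with non-negative entries, at least one of which is zero. The vector $g(z)$ is of this kind: its entry of index $0$ vanishes if $I\ne\varnothing$, and its entry of index $j$ vanishes if $I=\varnothing$. Let $\Omega$ be the open set of rays of $V$ represented by the vectors $v$ with $v_1=0$ and all other entries positive. The ray of $\pr g(z)$ belongs to $\Omega$ if and only if $z_1=1$ and $0<z_i<1$ for each $i\ge2$. On this open cell, $v=g(z)$ is given by
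\[
v_i=1-z_i\quad(i\ge2),\qquad v_0=1-\max_{i\ge2}v_i .
\]
Each ray of $\Omega$ has a unique representative with $v_1=0$ and $v_0+\max_{i\ge2}v_i=1$. So the preimage of $\Omega$ is mapped homeomorphically onto $\Omega$, and the degree is $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Fix $i\in\{1,\ldots,n-3\}$ and take $s=i+1$. We let $N$ vary. The image of $\iota_N$ lies in the apartments of finitely many automorphisms; let $D(N)$ be a bound for their degrees. Let $N'$ be such that $(s+1)D(N)<n+N'-2$. By Proposition~\ref{prop:theta} and Corollary~\ref{cor:convex}, applied with the parameter $N'$, the map $\theta_{N'}\circ\iota_N$ takes its values in the convex subset $C_{D(N)}(\id)$ of $V\setminus\{0\}$. Its degree is then zero.

We may thus choose $N_1<N_2<\cdots$ such that $\theta_{N_b}\circ\iota_{N_a}$ has degree $0$ for all $a<b$. For $a=b$, the degree is $\pm1$ by Proposition~\ref{prop:degree}. The classes of the spheres $\iota_{N_a}$ in $H_i(\XX_n,\ZZ)$ are then linearly independent: a non-trivial combination whose largest index is $b$ has a non-zero image under $\theta_{N_b}$. As $\XX_n$ is path-connected, these classes lie in the image of the Hurewicz map. This proves the first assertion, and gives $\pi_1(\XX_n)\ne1$.

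By the Cartan--Hadamard theorem \cite[Theorem~II.4.1]{BH}, the universal cover of a complete, connected, locally CAT(0) space is CAT(0), and hence contractible. For $n\ge5$ we have $\pi_2(\XX_n)\ne0$, so $\XX_n$ is not locally CAT(0).
\end{proof}

\section{Relations between elementary automorphisms}

In this last section we take $s=2$, so that $m=n-3$ and $A=R[x,y,u_1]$. We identify the plane $V$ with $\CC$ and write $\varepsilon_i=\pr(e_i)$. As $\varepsilon_0+\varepsilon_1+\varepsilon_2=0$, the origin lies in the interior of the triangle with vertices $\varepsilon_0,\varepsilon_1,\varepsilon_2$.

\subsection{The winding number of a relation}

For each $\varphi\in\Aut_k(A)$, we fix the base-point
\[
b(\varphi)=\pr\big(\mu(\varphi_1)+\cdots+\mu(\varphi_n)\big)\in C(\varphi).
\]

\begin{lem}\label{lem:star}
If the members of a family of automorphisms $\varphi$ have $n-2$ components in common, then the union of the sets $C(\varphi)$ is a star-shaped subset of $V\setminus\{0\}$.
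\end{lem}
\begin{proof}
The common components are algebraically independent and $R$ has transcendence degree $n-3$, so one of them, say $P$, is not in $R$. By Lemma~\ref{lem:poles} we have $\mu(P)\ne0$. The point $\pr\mu(P)$ then belongs to each of the convex sets $C(\varphi)$, and these avoid the origin by Corollary~\ref{cor:convex}(3).
\end{proof}

\begin{mydef}
Let $\varphi\in\Aut_k(A)$ and let $\sigma$ be an elementary automorphism. We denote by $\omega_N(\varphi,\sigma)$ the variation of the argument, divided by $2\pi$, along a path from $b(\varphi)$ to $b(\varphi\sigma)$ in $C(\varphi)\cup C(\varphi\sigma)$. For a word $W=\gamma_1\cdots\gamma_l$ in the generators of $\mathcal F$ and their inverses, we put
\[
\omega_N(\varphi,W)=\sum_{i=1}^l\omega_N(\varphi\gamma_1\cdots\gamma_{i-1},\gamma_i).
\]
\end{mydef}

By Lemma~\ref{lem:star}, such a path exists and its choice does not matter. Since $\omega_N(\varphi\sigma,\sigma^{-1})=-\omega_N(\varphi,\sigma)$, the number $\omega_N(\varphi,W)$ only depends on the class of $W$ in $\mathcal F$, and
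\begin{equation}\label{eq:cocycle}
\omega_N(\varphi,WW')=\omega_N(\varphi,W)+\omega_N(\varphi W,W').
\end{equation}
If $W$ is a relation, then $\omega_N(\varphi,W)\in\ZZ$ is the winding number of a loop. By \eqref{eq:cocycle}, the map $\omega_N(\id,\cdot)$ is a homomorphism on the group of relations, and the relations $W$ such that $\omega_N(\varphi,W)=0$ for every $\varphi$ form a normal subgroup $\mathcal R_N$ of $\mathcal F$.

\begin{lem}\label{lem:vanishing}
The group $\mathcal R_N$ contains all relations with two indices. If $3D<n+N-2$, it also contains all relations of degree at most $D$.
\end{lem}
\begin{proof}
For a relation with two indices, the successive automorphisms $\varphi\gamma_1\cdots\gamma_i$ have $n-2$ components in common. By Lemma~\ref{lem:star}, the loop lies in a star-shaped subset of $V\setminus\{0\}$. For a relation of degree at most $D$, it lies in the convex subset $C_D(\varphi)$ of $V\setminus\{0\}$, by Corollary~\ref{cor:convex}.
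\end{proof}

\subsection{A relation that winds and the proof of Theorem~\ref{thm:Umirbaev}}

Consider the three elementary automorphisms
\begin{equation}\label{eq:letters}
\alpha'\colon x\mapsto x-2yu_1-fu_1^2,\qquad \alpha''\colon y\mapsto y+fu_1,\qquad \beta\colon u_1\mapsto u_1+fx+y^2 .
\end{equation}
We write $\alpha=\alpha'\alpha''$ and define the word
\[
W_N=\alpha\,\beta\,\alpha\,\beta^{-1}\alpha^{-1}\beta\,\alpha^{-1}\beta^{-1}\in\mathcal F,
\]
which is the commutator of $\alpha$ and $\beta\alpha\beta^{-1}$.

\begin{prop}\label{prop:winds}
The word $W_N$ is a relation, and $\omega_N(\id,W_N)=\pm1$.
\end{prop}
\begin{proof}
Both $\alpha$ and $\beta$ fix $t_1,\ldots,t_m$ and $\Delta=fx+y^2$. A product $\varphi$ of these maps and of their inverses is thus determined by $\varphi(y)$ and $\varphi(u_1)$. Multiplying on the right by $\alpha^{\pm1}$ adds $\pm f\varphi(u_1)$ to $\varphi(y)$, and the component $\varphi(u_1)$ is kept at each of the two elementary steps. Multiplying by $\beta^{\pm1}$ adds $\pm\Delta$ to $\varphi(u_1)$ and keeps $\varphi(y)$. As $u_2=u_1+\Delta$, we obtain the following table, starting from the identity.
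\[
\begin{array}{|c|c|c|c|}
\hline
\text{factor} & \text{new }\varphi(y) & \text{new }\varphi(u_1) & \text{exponent of the kept component}\\ \hline
\alpha & y+fu_1 & u_1 & e_1\\
\beta & y+fu_1 & u_2 & e_1\\
\alpha & y+fu_1+fu_2 & u_2 & e_2\\
\beta^{-1} & y+fu_1+fu_2 & u_1 & e_2\\
\alpha^{-1} & y+fu_2 & u_1 & e_1\\
\beta & y+fu_2 & u_2 & e_2\\
\alpha^{-1} & y & u_2 & e_2\\
\beta^{-1} & y & u_1 & e_0\\ \hline
\end{array}
\]
The last row shows that $W_N$ is a relation.

For each elementary step, we join the two base-points by two segments through the point $\varepsilon_i$ given by the last column. Two consecutive such points, and the base-point between them, lie in the same convex set $C(\varphi)$. The loop is thus freely homotopic in $V\setminus\{0\}$ to the closed polygon with successive vertices $\varepsilon_1,\varepsilon_2,\varepsilon_1,\varepsilon_2,\varepsilon_0$. After removing the backtracking, this is the boundary of a triangle around the origin.
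\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Umirbaev}]
Let $H$ be the kernel of $G_D\to\Tame_n(k)$. Choose $2\le N_1<N_2<\cdots$ such that, for each $b$, the number $n+N_b-2$ is larger than $3D$ and than three times the degree of each of the relations $W_{N_1},\ldots,W_{N_{b-1}}$. By Lemma~\ref{lem:vanishing}, the normal subgroup $\mathcal R_{N_b}$ contains the defining relations of $G_D$, so $\omega_{N_b}(\id,\cdot)$ induces a homomorphism $H\to\ZZ$. It sends $W_{N_a}$ onto $0$ for $a<b$ by the same lemma, and onto $\pm1$ for $a=b$ by Proposition~\ref{prop:winds}. The classes of the $W_{N_a}$ in the abelianisation of $H$ are then linearly independent. The last assertion follows from Remark~\ref{rem:Umirbaev}.
\end{proof}

\subsection{Bounded generating sets and the proof of Theorem~\ref{thm:bounded}}

Let $\Sigma_0$ be the finite set of generators of $\Gamma_n$ given in the introduction. We first rewrite $W_N$ in these generators, without changing its winding number.

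\begin{lem}\label{lem:rewrite}
There is a relation $W'_N$, whose letters belong to $\Sigma_0^{\pm1}$, such that $\omega_N(\id,W_N')=\pm1$.
\end{lem}
\begin{proof}
Let $\mathcal U$ be the quotient of $\mathcal F$ by the normal closure of the relations with two indices, and let $\mathcal U_0\subseteq\mathcal U$ be the subgroup generated by $\Sigma_0$. We claim that $\sigma_i(M)\in\mathcal U_0$ for each non-constant monomial $M$ that omits $x_i$ and at least one other variable $x_j$. We argue by induction on $\deg M$, the case $\deg M\le2$ being clear. Otherwise, write $M=x_lM'$. By \eqref{eq:conj}, we have
\[
\sigma_j(M')\,\sigma_i(x_jx_l)\,\sigma_j(M')^{-1}=\sigma_i(x_jx_l)\,\sigma_i(M).
\]
This relation has two indices, so it holds in $\mathcal U$. As $M'$ omits $x_j$ and $x_i$, we have $\sigma_j(M')\in\mathcal U_0$ by induction. This proves the claim.

Each of the three maps \eqref{eq:letters} adds to one variable an integral combination of monomials of this kind. Indeed, $yu_1$ omits $x$ and $t_1$, the monomials $fu_1^2$ and $fu_1$ omit $x$ and $y$, the monomial $fx$ omits $u_1$ and $y$, and $y^2$ omits $u_1$ and $x$. As $\sigma_i(P+Q)=\sigma_i(P)\sigma_i(Q)$ in $\mathcal U$, the class of $W_N$ belongs to $\mathcal U_0$. Let $W_N'$ be a word in $\Sigma_0^{\pm1}$ with the same class. It is a relation, and $\omega_N(\id,W'_N)=\omega_N(\id,W_N)$ by Lemma~\ref{lem:vanishing}.
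\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Suppose that $G$ is presented by a bounded set $\Sigma$ and by relations of length at most $L\ge1$. After adding finitely many generators and relations, and increasing $L$, we may assume that $\Sigma_0\subseteq\Sigma$. Let $D$ be a bound for the degrees of all products of at most $L$ elements of $\Sigma^{\pm1}$, and choose $N\ge 2$ such that $3D<n+N-2$.

Let $\varphi\in\Aut_k(A)$ and $\gamma\in\Sigma^{\pm1}$. By Corollary~\ref{cor:convex}, the segment from $b(\varphi)$ to $b(\varphi\gamma)$ lies in $C_D(\varphi)\subseteq V\setminus\{0\}$. Let $\omega'(\varphi,\gamma)$ be the variation of the argument along this segment, divided by $2\pi$. As before, $\omega'$ extends to the free group on $\Sigma$ and satisfies \eqref{eq:cocycle}.

If $W$ is a relation of length at most $L$, then the corresponding polygon lies in the convex set $C_D(\varphi)$, so $\omega'(\varphi,W)=0$ for every $\varphi$. The relations with this vanishing property form a normal subgroup. So by our assumption, $\omega'(\id,W)=0$ for every relation $W$ between elements of $\Sigma$.

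On the other hand, for $\gamma\in\Sigma_0^{\pm1}$ we have $\omega'(\varphi,\gamma)=\omega_N(\varphi,\gamma)$, since both numbers are computed along paths in $C_D(\varphi)$ with the same endpoints. Lemma~\ref{lem:rewrite} then gives $\omega'(\id,W_N')=\pm1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fp}]
(1): The set $\Aff_n(k)\cup\{\sigma_1(x_2^2)\}$ is bounded, and the multiplication table of $\Aff_n(k)$ consists of relations of length $3$. By Theorem~\ref{thm:bounded}, finitely many further relations cannot define $\Tame_n(k)$.

(2): Write $G=G_{\FF_p,(1,\ldots,1,2)}\subseteq\Gamma_n$. As $\Gamma_n$ is not finitely presented by Theorem~\ref{thm:bounded}, it suffices to show that $G$ has finite index in it.

We first check that $\sigma_i(x_j^2)\in G$ for all $i\ne j$, using \eqref{eq:conj} repeatedly. The linear generators of $G$ generate a unitriangular group $U$, which contains $\sigma_i(x_j)$ for all $i<j$. For $1<j<n$, we conjugate $\sigma_n(x_1^2)$ by $\sigma_1(\pm x_j)$. As $(x_1+x_j)^2+(x_1-x_j)^2=2x_1^2+2x_j^2$ and $p$ is odd, we find $\sigma_n(x_j^2)\in G$. For distinct $i,j<n$, conjugating $\sigma_i(x_n)$ by $\sigma_n(x_j^2)$ gives $\sigma_i(x_j^2)\in G$. Finally, conjugating this element by $\sigma_j(\pm x_n)$ gives $\sigma_i(x_n^2)\in G$.

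Let $H\subseteq\Gamma_n$ be generated by the $\SL_n(\FF_p)$-conjugates of the $\sigma_i(x_j^2)$. It is normalised by $\SL_n(\FF_p)$, and it contains each $\sigma_i(x_jx_l)$ because $2x_jx_l=(x_j+x_l)^2-x_j^2-x_l^2$. So $\Gamma_n=H\cdot\SL_n(\FF_p)$, and $H$ has finite index in $\Gamma_n$. Each generator of $H$ has the form
\[
(x_1+v_1\ell^2,\ldots,x_n+v_n\ell^2),
\]
where $v$ is a non-zero vector and $\ell$ is a non-zero linear form with $\ell(v)=0$. Choose a complete flag of $\FF_p^n$ whose line is $\FF_pv$ and whose hyperplane is $\ker\ell$. By the Bruhat decomposition, some element of $U$ sends it onto a flag of coordinate subspaces. Our generator is therefore conjugate under $U$ to a power of some $\sigma_i(x_j^2)$, and belongs to $G$. Hence $H\subseteq G$, and $G$ has finite index in $\Gamma_n$.
\end{proof}

\end{document}
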